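\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,indentfirst}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1. }}{\hfill$\blacksquare$\par\medskip}

\title{On global existence and blow-up for the periodic\\ ``good'' Boussinesq equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which real solutions of the periodic ``good'' Boussinesq equation exist for all time. The data may have any size in $H^{-1/2}(\T)\times H^{-3/2}(\T)$, the endpoint of the local theory. A solution is global if and only if its orbit is relatively compact, and this happens if and only if the Floquet solutions of the initial Lax operator and of its adjoint have monotone argument. Off a nowhere dense set of data, one real value of the spectral parameter suffices to certify global existence.
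\end{abstract}

\section{Introduction}

This paper deals with real solutions of the problem
\begin{equation}\label{NLB}
\left\{\begin{array}{l}
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0,\qquad x\in\T=\R/2\pi\Z,\\
u(0)=u_0,\quad u_t(0)=\partial_xv_0.
\end{array}\right.
\end{equation}
We denote the mean of $f$ over $\T$ by $[f]$, and define $v$ by $u_t=v_x$ and $[v]=[v_0]$.

The local theory for $(u_0,v_0)\in H^s\times H^{s-1}$ is complete. Fang and Grillakis \cite{FG} reached $s=0$, Farah and Scialom \cite{FS} obtained $s>-1/4$, and Oh and Stefanov \cite{OS} obtained $s>-3/8$. Kishimoto \cite{K} then proved local well-posedness in
\[
\X=H^{-1/2}(\T)\times H^{-3/2}(\T),
\]
and ill-posedness for $s<-1/2$. Each datum in $\X$ therefore has a maximal solution, defined on an interval $(T_-,T_+)$. We call the solution \emph{global} if this interval is $\R$, and we write $\G$ for the set of data with a global solution.

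Less is known about $\G$. Blow-up does occur, by the convexity arguments of Kalantarov and Ladyzhenskaya \cite{KL} and Sachs \cite{S}. On the line, sufficient conditions for global existence in the energy space were given by Linares \cite{Li} and Liu \cite{Liu}. At the endpoint regularity, global well-posedness for \emph{small} data was proved recently by Harrop-Griffiths \cite{HG} on the line, and by Chen and Shan \cite{CS} on the line and, for data of mean zero, on the circle. These two papers are the closest to ours.

Our aim is to remove the smallness assumption and identify $\G$ exactly. The answer involves the Lax operator \cite{Z,M}
\begin{equation}\label{L}
L=\partial_x^3+a\partial_x+\tfrac12a_x+p,\qquad a=\frac{2u-1}4,\quad p=\frac{v}{4\sqrt3}.
\end{equation}
As explained in Section 2, for $(u,v)\in\X$ and $\lambda\in\C$ the equation $L\psi=\lambda\psi$ has a three-dimensional space of solutions in $H^1_{loc}(\R)$, and $\Im(\bar\psi\psi')$ is continuous for each of them. The eigenvalues $\mu$ of the translation by $2\pi$ on this space are the \emph{multipliers}. Its eigenfunctions are the \emph{Floquet solutions}.

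\begin{defi}
A Floquet solution $\psi$ is \emph{rotating} if $\Im(\bar\psi\psi')$ has no zero on $\R$. Its \emph{angle} is then the absolute value of the increment of $\arg\psi$ over one period.
\begin{enumerate}
\item[$(i)$] A pair $(u,v)\in\X$ satisfies \emph{condition (R)} if, for every $\lambda\in\C\setminus\R$, the Floquet solutions that belong to algebraically simple multipliers are rotating.
\item[$(ii)$] $\W$ is the set of $(u,v)\in\X$ that have, for some $\lambda\in\R$, a rotating Floquet solution of angle less than $\pi$.
\end{enumerate}
\end{defi}

Our results are the following.

\begin{theo}\label{t1}
For $(u_0,v_0)\in\X$ the following statements are equivalent.
\begin{enumerate}
\item[$(i)$] The solution of \eqref{NLB} is global.
\item[$(ii)$] The orbit $\{(u,v)(t):T_-<t<T_+\}$ is relatively compact in $\X$.
\item[$(iii)$] Both $(u_0,v_0)$ and $(u_0,-v_0)$ satisfy condition (R).
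\end{enumerate}
\end{theo}

\begin{theo}\label{t2}
For all $r,\eta>0$ there is $C$ such that $\|(u_0,v_0)\|_\X\le r$ implies
\[
\|(u,v)(t)\|_\X\le C\qquad\text{for } 0\le t<T_+-\eta .
\]
If $T_+=\infty$, the forward orbit is relatively compact. The map $T_+:\X\to(0,\infty]$ is continuous, and so $\G$ is closed.
\end{theo}

\begin{theo}\label{t3}
The set $\W$ is open, invariant under the flow, and contained in $\G$. The set $\G\setminus\W$ is nowhere dense in $\X$.
\end{theo}

\begin{coro}\label{c1}
$(i)$ Let $v_0=0$, and let $u_0\in H^{-1/2}(\T)$ satisfy
\begin{equation}\label{hill}
\int_0^{2\pi}(2u_0-1)|f|^2\,dx\le16\int_0^{2\pi}|f'|^2\,dx
\end{equation}
for all smooth $f$ with $f(x+2\pi)=if(x)$. Then the solution is global. This applies to every $u_0\le1$, whatever its size.

$(ii)$ Among the data with $[u_0]\ge1$, those whose solution is not global form an open and dense subset.
\end{coro}

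Testing with $\psi=e^{\kappa x}$ shows that $\W$ contains every constant datum with $u_0<1$. Thus Theorem \ref{t3} includes the periodic small data global existence result of \cite{CS}, with no condition on the means. The set $\G\setminus\W$ is not empty, since it contains the constants $u_0\geq1$. When $(iii)$ fails, Theorem \ref{t1} says that at least one of $T_\pm$ is finite, but it does not say which.

Several of our tools come from earlier work. The periodic spectral theory of $L$ with small coefficients is due to McKean \cite{M}; see also Badanin and Korotyaev \cite{BK}. Condition (R) is in the spirit of the criterion of Dubrovin and Natanzon \cite{DN} for the smoothness of real finite-gap solutions of KP-II. Cazenave \cite{C} used a virial identity to bound global finite-energy solutions of Klein--Gordon equations. Sobolev norms are recovered by integrating in the spectral parameter, as in \cite{KVZ,HG,CS}. The first order systems below are variants of the Miura transformation (see \cite{CL}), and our use of the zero number follows the idea behind the Floquet bundles of Chow, Lu and Mallet-Paret \cite{CLM}.

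Three observations make large data accessible. First, the Floquet solution at an imaginary value of $\lambda$ obeys an exact virial identity in which the quartic term has a favorable sign. Second, Floquet solutions evolve by a heat equation, so the total variation of their argument is a Lyapunov function. Third, under (R) the quotient $\psi'/\psi$ maps a half-plane with small holes into a half-plane, and this prevents concentration.

Section 2 sets up the spectral problem. Theorem \ref{t2} is proved in Section 3, and Theorem \ref{t1} in Sections 4 and 5. Section 6 contains the proofs of Theorem \ref{t3} and Corollary \ref{c1}.

\section{Preliminary Results}

We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|_r$ for the norm of $L^r(\T)$. Integrals without limits are over $\T$, unless they are taken in $t$.

By \cite[Theorem 1.1]{K}, the data in any ball of $\X$ have solutions in $C([-T,T];\X)$ with a common $T>0$. These solutions are unique in an auxiliary space containing the smooth functions, and are Lipschitz functions of the data. Hence the norm tends to infinity at a finite endpoint $T_\pm$, and solutions depend continuously on the data on compact subintervals of $(T_-,T_+)$.

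Smooth data give solutions that are smooth on all of $(T_-,T_+)$. Indeed, the conserved energy $\int\frac12(v^2+u^2+u_x^2)-\frac13u^3$ and the inequality $\|u\|_3^3\lesssim\|u\|_{H^1}^{4/3}\|u\|_{H^{-1/2}}^{5/3}$ keep $\|u\|_{H^1}$ locally bounded, and Duhamel's formula then controls the higher norms. So on compact time intervals every solution is a uniform limit in $\X$ of smooth solutions.

From now on we use the unknown $q=(a,p)$ of \eqref{L}, and rename $\sqrt3\,t$ as $t$. The equation becomes
\begin{equation}\label{sys}
a_t=2p_x,\qquad p_t=-\left(\tfrac16a_{xx}+\tfrac13a^2\right)_x,
\end{equation}
that is, $L_t=[\partial_x^2+\frac23a,L]$. The mean $[a]$ is conserved, and $(a,-p)(-t)$ is again a solution.

To give a meaning to $L\psi=\lambda\psi$ we use the classical device of quasi-derivatives. Consider the system
\begin{equation}\label{ode}
Y'=\left(\begin{pmatrix}0&1&0\\0&0&1\\ \lambda&0&0\end{pmatrix}+A\right)Y,\qquad
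A=\begin{pmatrix}b_1&0&0\\e_1&b_2&0\\e_0&e_2&b_3\end{pmatrix},\qquad b_1+b_2+b_3=0,
\end{equation}
with $A$ real and periodic, and $Y=(y_1,y_2,y_3)^T$. For smooth $A$, eliminating $y_2$ and $y_3$ gives $L\psi=\lambda\psi$ for $\psi=y_1$, where
\begin{equation}\label{miura}
\begin{split}
a&=(b_3-b_1)'+b_1b_2-b_3^2-e_1-e_2,\\
\tfrac12a'+p&=-b_1''+(b_1b_2-e_1)'+b_3b_1'-b_3(b_1b_2-e_1)+b_1e_2-e_0.
\end{split}
\end{equation}
Given $q\in\X$, define $b_1,b_3\in H^{1/2}$ of mean zero by $-b_1''=\frac12a'+p-[p]$ and $(b_3-b_1)'=a-[a]$. Since $H^{1/2}\cdot H^{-1/2}\subset H^{-3/4}$, the primitive $\gamma$ of $b_3b_1'-[b_3b_1']$ with mean zero lies in $H^{1/4}\subset L^4$. Put
\[
e_1=b_1b_2+\gamma,\qquad e_2=-\gamma-b_3^2-[a],\qquad e_0=[b_3b_1']+b_3\gamma+b_1e_2-[p].
\]
The resulting matrix $A_q$ satisfies \eqref{miura}, and $q\mapsto A_q$ is continuous from $\X$ to $L^2$ and bounded on bounded sets. By definition, the solutions of $L\psi=\lambda\psi$ are the first components of the solutions of \eqref{ode} with $A=A_q$.

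A \emph{representation} of $q$ is any matrix $A$ obtained from $A_q$ by a substitution $Y\mapsto GY$, where $G\in H^1(\T)$ is real and lower triangular with unit diagonal. Such an $A$ has the form \eqref{ode}, its entries are in $L^2$, and its diagonal $b$ is in $H^{1/2}$. It satisfies \eqref{miura}, by density. The substitution changes neither $\psi$ nor the continuous function
\[
W=\Im(\bar y_1y_2)=\Im(\bar\psi\psi').
\]
For a Floquet solution without zeros we write
\[
\psi'/\psi=b_1+y_2/y_1=\sigma+i\varphi,\qquad \kappa=[\sigma+i\varphi],\qquad\text{so that }\mu=e^{2\pi\kappa}.
\]
Near a simple multiplier, $\sigma\in H^{1/2}$ and $\varphi\in H^1$ depend continuously on $(q,\lambda)$.

We next treat large $\lambda=z^3$. Let $\omega=e^{2\pi i/3}$, and set
\[
|A|_k=\sum_{j\ge l}k^{l-j}\|A_{jl}\|_2,\qquad d(z)^2=\sum_{j=1,2}\ \sum_{n\in\Z}|in-(\omega^j-1)z|^{-2}.
\]
The function $d$ is finite off the set $\Sigma=\{ne^{\pm i\pi/3}/\sqrt3:n\in\Z\}$.

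\begin{lemm}\label{lpert}
If $\epsilon=d(z)|A|_{|z|}$ is smaller than an absolute constant, then \eqref{ode} with $\lambda=z^3$ has a Floquet solution without zeros such that
\[
\Big\|\frac{y_2}{zy_1}-1\Big\|_\infty+\Big\|\frac{y_3}{z^2y_1}-1\Big\|_\infty\lesssim\epsilon,\qquad|\kappa-z|\lesssim|A|_{|z|}.
\]
The two quotients and $\kappa$ are holomorphic in $z$ and continuous in $A$. Conjugating $z$ conjugates them.
\end{lemm}

\begin{pf}
Substitute $y_j=\sum_l(\omega^{l-1}z)^{j-1}Z_l$. Then $Z'=(z\,\mathrm{diag}(1,\omega,\omega^2)+\tilde A)Z$ with $\|\tilde A\|_2\lesssim|A|_{|z|}$. The vector $Z=Z_1\zeta$, where $\zeta=(1,\zeta_2,\zeta_3)^T$, is a solution if
\[
Z_1'=(z+(\tilde A\zeta)_1)Z_1,\qquad \zeta_j'-(\omega^{j-1}-1)z\zeta_j=(\tilde A\zeta)_j-\zeta_j(\tilde A\zeta)_1\quad(j=2,3).
\]
On periodic functions, the operator on the left of the last equation has an inverse of norm $\lesssim d(z)$ from $L^2$ to $L^\infty$. The contraction principle gives a unique periodic $(\zeta_2,\zeta_3)$ in the unit ball of $L^\infty$, and its norm is $\lesssim\epsilon$. Since $\psi=Z_1(1+\zeta_2+\zeta_3)$, all the assertions follow.
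\end{pf}

Fix a small absolute constant $\epsilon_0$, and define the \emph{scale} of $q$ by
\[
K(q)=\inf\{k\ge1:\ |A|_k\le\epsilon_0k^{1/2}\text{ for some representation $A$ of }q\}.
\]
Then $K(q)\lesssim1+\|A\|_2^2$ for every representation, and $\|A\|_2\lesssim K(q)^{5/2}$ for some representation.

\begin{lemm}\label{lasym}
$(i)$ If $k>K(q)$, the multipliers at $\lambda=-ik^3$ have distinct moduli. The middle one has a Floquet solution $\psi_k$ without zeros, for which $\varphi=k(1+\delta)$ with $\|\delta\|_\infty\le1/10$.

$(ii)$ Let $q$ range over a compact set, and let $\eta>0$ be small. There is $R_\eta$ such that, for $|z|>R_\eta$ and $\mathrm{dist}(z,\Sigma)>\eta$, there is a Floquet solution at $\lambda=z^3$ without zeros, for which $|\kappa-z|\le\eta$ and $\varphi$ has the sign of $\Im z$. Here $\kappa$ is holomorphic in $z$ and continuous in $q$.
\end{lemm}

\begin{pf}
For $(i)$ apply Lemma \ref{lpert} at the three points $z=\omega^jik$. At these points $d(z)\lesssim k^{-1/2}$, and $\Re z$ takes the values $0$ and $\pm\sqrt3k/2$.

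For $(ii)$ note that $d(z)\lesssim1/\eta$. Take $G_{21}$ and $-G_{32}$ to be Fourier truncations of $b_1$ and $b_3$, and $G_{31}=0$. This makes $\|b\|_2$ as small as we wish, uniformly in $q$, and the other entries stay bounded in $L^2$. So $|A|_{|z|}$ is as small as we wish for large $|z|$. Lemma \ref{lpert} gives $|\kappa-z|\le\eta$ and $|r/z-1|\le\eta$, where $r=y_2/y_1$. This determines the sign of $\varphi=\Im r$ when $|\Im z|\ge|z|/10$. In the remaining sectors, Cauchy's estimate gives $|\partial_zr-1|\le1/2$ once $R_\eta$ is increased, and $r$ is real for real $z$.
\end{pf}

Call $R$ \emph{admissible} if it is large and $\sqrt3R\in\Z+\frac12$. Then $(ii)$ applies on the whole circle $|z|=R$. The differences of the three cube roots of $\lambda$ stay at distance at least $1/2$ from $i\Z$, so these roots give three distinct multipliers.

\begin{lemm}\label{lflow}
Let $q(t)$ be a solution on a compact interval containing $0$. There is a fundamental matrix $\Phi(x,t,\lambda)$ of \eqref{ode} with $A=A_{q(t)}$ that is continuous, entire in $\lambda$, real for real $\lambda$, and satisfies
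\[
\Phi(x+2\pi,t,\lambda)=\Phi(x,t,\lambda)M(\lambda)
\]
with $M$ independent of $t$. In particular, the multipliers are conserved.
\end{lemm}

\begin{pf}
For smooth $q$, the Lax equation is the compatibility condition for
\begin{equation}\label{heat}
L\psi=\lambda\psi,\qquad\psi_t=\psi_{xx}+\tfrac23a\psi.
\end{equation}
The joint solutions form a three-dimensional space that is invariant under translation by $2\pi$. We choose the basis with $\Phi(0,0,\lambda)=I$.

In general, approximate $q$ by smooth solutions. All the values taken lie in one compact subset of $\X$. Fix a nonzero test function $\chi\ge0$ on $\R$, and a bounded interval $J$ containing its support. For bounded $\lambda$, the norms $|Y(0)|$, $(\int_\R\chi|\psi|^2)^{1/2}$ and $\|\psi\|_{H^1(J)}$ on the solutions of \eqref{ode} are uniformly equivalent, by compactness. Moreover,
\[
\Big|\frac d{dt}\int_\R\chi|\psi|^2\Big|=\Big|\int_\R\chi''|\psi|^2-2\chi|\psi_x|^2+\tfrac43a\chi|\psi|^2\Big|\lesssim\|\psi\|_{H^1(J)}^2.
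\]
Gronwall's inequality bounds $\Phi$ and $\Phi^{-1}$ locally uniformly. By \eqref{heat}, $\psi_t$ is bounded in $H^{-1}_{loc}$. So along a subsequence the functions $\psi$ converge in $C_tL^2_{loc}$, locally uniformly in $\lambda$. The map $Y(0)\mapsto\psi$ is injective and depends continuously on $(q,\lambda)$, so the matrices $\Phi$ converge as well.
\end{pf}

For smooth solutions, \eqref{heat} shows that $m=\sigma+i\varphi$ satisfies
\begin{equation}\label{meq}
m_t=(m_x+m^2+\tfrac23a)_x,\qquad\text{and hence}\qquad\varphi_t=(\varphi_x+2\sigma\varphi)_x.
\end{equation}
By approximation, the second equation holds weakly for every solution, as long as the multiplier is simple and $\psi$ has no zeros. In particular $[\varphi]$ is then conserved.

For a rotating Floquet solution we also put
\[
\nu=\varphi'/\varphi,\qquad U=-(2\sigma+\nu),\qquad Q=3\sigma^2+3\sigma\nu+\nu^2=\tfrac34U^2+\tfrac14\nu^2.
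\]

\begin{lemm}\label{lrep}
Let $\psi$ be a rotating Floquet solution and let $k\ge0$. Then $q$ has the representation
\begin{equation}\label{rep}
b=(\sigma,\sigma+\nu,U),\quad e_1=k^2-\varphi^2,\quad e_2=-k^2-\frac{\Im\lambda}\varphi,\quad e_0=-\Re\lambda-k^2(3\sigma+\nu).
\end{equation}
Consequently
\begin{equation}\label{aid}
a=\tfrac32U'+\tfrac12\nu'-Q+\varphi^2+\frac{\Im\lambda}{\varphi}.
\end{equation}
\end{lemm}

\begin{pf}
Since $\varphi=\Im(y_2/y_1)$ has no zeros, there is a substitution $G$ of the allowed form with $GY=\psi\,(1,i\varphi,-k^2)^T$. Insert this vector in \eqref{ode} and separate real and imaginary parts to get \eqref{rep}. Then \eqref{aid} follows from \eqref{miura}.
\end{pf}

\section{A priori estimates}

Until the end of the proof of Theorem \ref{t2}, the functions $\sigma,\nu,U,\delta$ are those of the solution $\psi_k$ in Lemma \ref{lasym}$(i)$. Here $\Im\lambda=-k^3$, and $\varphi^2-k^3/\varphi=k^2\big(3\delta+\delta^3/(1+\delta)\big)$. Integrating \eqref{aid} gives
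\begin{equation}\label{Ek}
E_k:=\int\Big(Q-\frac{k^2\delta^3}{1+\delta}\Big)=3k^2\int\delta-\int a.
\end{equation}
Therefore $E_k$ is conserved on every time interval on which $K(q(t))<k$.

\begin{lemm}\label{lE}
Let $A$ be a representation of $q$ with $\|A\|_2\le M_0$, and let $B=1+\|b\|_{H^{1/2}}$. There are $c,C>0$, depending only on $M_0$, such that for $k\ge C$
\begin{equation}\label{Ebd}
c\sum_{|n|\ge Ck}|\hat b(n)|^2-Ck^{-3/2}B^2\le E_k\le C\sum_n\min\Big(1,\frac{n^2}{k^2}\Big)|\hat b(n)|^2+Ck^{-3/2}B^2.
\end{equation}
In particular, $|E_k|\lesssim B^2/k$.
\end{lemm}

\begin{pf}
Let $z=ik$, and write $y_2/y_1=z(1+w_1)$ and $y_3/y_1=z^2(1+w_2)$. Then $\delta=\Re w_1$ and $\sigma=b_1-k\Im w_1$. By Lemma \ref{lpert}, $\|w\|_\infty\lesssim k^{-1/2}$. The system \eqref{ode} gives
\begin{equation}\label{ric}
w'-z\begin{pmatrix}-2&1\\-1&-1\end{pmatrix}w=\begin{pmatrix}b_2-b_1\\b_3-b_1\end{pmatrix}+F,
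\end{equation}
where
\[
F_1=-zw_1^2+(b_2-b_1)w_1+\frac{e_1}z,\qquad F_2=-zw_1w_2+(b_3-b_1)w_2+\frac{e_2(1+w_1)}z+\frac{e_0}{z^2}.
\]
The matrix in \eqref{ric} has the eigenvalues $(-3\pm i\sqrt3)/2$. So the inverse of the operator on the left has symbol $O((|n|+k)^{-1})$, and
\begin{gather*}
k\|w\|_2+\|w'\|_2\lesssim1+\|F\|_2,\qquad\|w\|_\infty\lesssim k^{-3/4}B+k^{-1/2}\|F\|_2,\\
\|F\|_2\lesssim\|w\|_\infty(1+k\|w\|_2)+k^{-1}.
\end{gather*}
For large $k$ these inequalities give first $k\|w\|_2+\|w'\|_2\lesssim1$, and then $\|w\|_\infty+\|F\|_2\lesssim k^{-3/4}B$. Since $\nu=\delta'/(1+\delta)$, we conclude that
\[
(\sigma,\nu,k\delta)=S(D/k)b+O_{L^2}(k^{-3/4}B).
\]
Here $S(D/k)$ is the Fourier multiplier that sends $b$ to $(\sigma,\delta',k\delta)$ when $F$ is dropped from \eqref{ric}.

The symbol $S(\xi)$ is rational, independent of $k$, and has no real poles. As $|\xi|\to\infty$, we have $S(\xi)b\to(b_1,b_2-b_1,0)$, and this limit is injective on vectors with $b_1+b_2+b_3=0$. For constant $b$, adding the two equations gives $zw_1=-b_1$, so that $\sigma=\delta=0$. Thus $S(0)=0$ and $|S(\xi)|\lesssim\min(1,|\xi|)$.

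As $Q$ is positive definite in $(\sigma,\nu)$, the bounds \eqref{Ebd} hold for $\int Q$. The cubic term in $E_k$ is $\lesssim\|\delta\|_\infty\|k\delta\|_2^2\lesssim k^{-3/2}B^2$.
\end{pf}

\begin{lemm}\label{lcomp}
Suppose that $K(q(t))\le K_0$ on an interval $I\ni0$. Then $q(I)$ is relatively compact in $\X$, and is bounded in terms of $K_0$ and $\|q(0)\|_\X$.
\end{lemm}

\begin{pf}
Choose representations $A(t)$ that are bounded in $L^2$, with $A(0)=A_{q(0)}$. Integrate \eqref{Ebd} over $k\ge N$ and use the conservation of $E_k$. For all large $N$ we get
\[
\sum_{|n|\ge2CN}|n||\hat b(t,n)|^2\lesssim\sum_n\min\Big(|n|,\frac{n^2}N\Big)|\hat b(0,n)|^2+N^{-1/2}\big(B(0)^2+B(t)^2\big).
\]
The frequencies $|n|<2CN$ contribute $O(N)$ to $B(t)^2$. Fixing a large $N$, we can absorb the last term and find that $B(t)$ is bounded. Letting $N\to\infty$ then shows that $\{b(t)\}$ is relatively compact in $H^{1/2}$. By \eqref{miura}, $a-(b_3-b_1)'$ is bounded in $L^2$, and $\frac12a'+p+b_1''$ is bounded in $H^{-1}$. The lemma follows.
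\end{pf}

The next lemma is the main estimate of this section.

\begin{lemm}\label{lvir}
There is $C_0$, depending only on a bound for $\|q(0)\|_\X$, with the following property. If $k\ge C_0$ and $K(q(t))<k$ on $[0,t']$, then $K(q(t))<k/2$ on $[0,t'-k^{-1/4}]$.
\end{lemm}

\begin{pf}
By Lemma \ref{lE} at $t=0$ and by \eqref{Ek}, we have $|E_k|\lesssim1/k$ and $k^2|[\delta]|\lesssim1$ on $[0,t']$. For smooth solutions, \eqref{meq} and \eqref{aid} give the closed system
\[
\delta_t=-\big((1+\delta)U\big)_x,\qquad U_t=\big(\tfrac13\nu_x+H\big)_x,\qquad H=\tfrac12U^2-\tfrac16\nu^2+k^2\Big(2\delta^2-\frac43\,\frac{\delta^3}{1+\delta}\Big).
\]
Let $h$ be the primitive of $\delta-[\delta]$ with mean zero, and let $V=-\int hU$. Using $\delta_x=(1+\delta)\nu$, we find
\[
V'=\int(1+\delta)\big(U^2-\tfrac13\nu^2\big)+\int(\delta-[\delta])H-[U]\int(1+\delta)U.
\]
Adding $2E_k$ gives
\begin{equation}\label{vir}
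V'+2E_k=\int\Big(\frac{5+3\delta}2U^2+\frac{1-3\delta}6\nu^2+\frac23\,\frac{k^2\delta^4}{1+\delta}\Big)-[U]\int(1+\delta)U-[\delta]\int H.
\end{equation}
We also have
\begin{equation}\label{mass}
\frac d{dt}\|\delta\|_2^2=2\int(1+\delta)^2\nu U.
\end{equation}
All the integrals in \eqref{vir} and \eqref{mass} are continuous functions of $q\in\X$. So both identities hold for our solution, by approximation.

Let $\mathcal D=\int(U^2+\nu^2+k^2\delta^4)$. Since $\|\delta\|_\infty\le1/10$, the last two terms of \eqref{vir} are bounded in absolute value by
\[
\tfrac{23}{20}\int U^2+\tfrac1{60}\int\nu^2+C\int\delta^2,\qquad\text{and}\qquad C\int\delta^2\le\tfrac14k^2\int\delta^4+C'k^{-2}.
\]
Hence
\[
V'\ge c\mathcal D-C/k,\qquad|V|\lesssim\|\delta\|_4\|U\|_2\lesssim k^{-1/2}\mathcal D^{3/4}.
\]

Put $\ell=k^{-1/4}$ and let $t_1\in[\ell,t'-\ell]$. Take a cutoff $0\le\chi(t)\le1$ supported in $|t-t_1|\le\ell$, equal to $1$ on $I=\{|t-t_1|\le\ell/2\}$, with $|\chi'|\lesssim1/\ell$. Then
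\[
\int\chi^4\mathcal D\,dt\lesssim\frac\ell k+\frac1{\ell k^{1/2}}\int\chi^3\mathcal D^{3/4}\,dt.
\]
By Young's inequality, $\int_I\mathcal D\,dt\lesssim\ell k^{-1}+\ell^{-3}k^{-2}\lesssim k^{-5/4}$. At some time in $I$ we thus have $\mathcal D\lesssim1/k$, and so $\|\delta\|_2^2\lesssim k^{-3/2}$. Now \eqref{mass} gives $\|\delta(t_1)\|_2^2\lesssim k^{-5/4}$, and \eqref{Ek} gives $\int Q(t_1)\lesssim k^{3/4}$. At time $t_1$, the representation \eqref{rep} therefore satisfies
\[
|A|_{k/4}\lesssim\|U\|_2+\|\nu\|_2+k\|\delta\|_2\lesssim k^{3/8}.
\]
This is less than $\epsilon_0(k/4)^{1/2}$ if $C_0$ is large, so $K(q(t_1))\le k/4$. On $[0,\ell]$ the local theory gives $K(q(t))<C_0/2$, again if $C_0$ is large.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t2}]
Increase $C_0$ so that $\sum_{j\ge1}(2^jC_0)^{-1/4}\le\eta$. If $t+\eta<T_+$, then $K(q)<2^jC_0$ on $[0,t+\eta]$ for some $j$. Apply Lemma \ref{lvir} with $k=2^jC_0,\dots,2C_0$ in turn. We get $K(q)<C_0$ on $[0,t]$. Lemma \ref{lcomp} now gives the bound and the compactness.

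By the local theory, $T_+$ is lower semicontinuous. Suppose that $q_n\to q$, that $T_+(q)<\infty$, and that $T_+(q_n)\ge T_+(q)+\eta$. The solutions with data $q_n$ are then uniformly bounded on $[0,T_+(q))$. So is their limit, which is impossible. Thus $T_+$ is continuous, and so is $T_-$ by time reversal.
\end{pf}

We shall need one more way to bound the scale. It rests on an inequality of Schwartz \cite{Sch}, of which \cite{BFP} gives an elementary proof: if $f\in H^1(\T)$ is positive and $[f]=1$, then
\begin{equation}\label{schw}
\int f^2\le2\pi+\int(f'/f)^2.
\end{equation}

\begin{lemm}\label{langle}
Let $\psi$ be a rotating Floquet solution with $\varphi>0$ and $\rho=[\varphi]<1/2$. Put $N=1+|\Im\lambda|\,\|1/\varphi\|_\infty$. Then
\[
\|\sigma\|_2^2+\|\nu\|_2^2\lesssim N,\qquad K(q)\lesssim N^4,
\]
with constants depending only on $\lambda$, $\rho$ and $[a]$. If $\lambda$ is real, then $[a]\le\rho^2$.
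\end{lemm}

\begin{pf}
Integrate \eqref{aid} and apply \eqref{schw} to $\varphi/\rho$. This gives
\[
\tfrac34\int U^2+\big(\tfrac14-\rho^2\big)\int\nu^2\le2\pi(\rho^2-[a])+\Im\lambda\int\frac1\varphi,
\]
which proves the first and last claims. By \eqref{schw} again, $\|\varphi\|_2^2\lesssim N$, and so $\|\varphi\|_\infty\le\rho+\|\varphi\|_2\|\nu\|_2\lesssim N$. The representation \eqref{rep} with $k=0$ thus has $\|A\|_2\lesssim N^2$.
\end{pf}

\section{Necessity of condition (R)}

Let $\Gamma$ be the normalization of the curve $\det(M(\lambda)-\mu)=0$. It is a three-sheeted branched cover of the $\lambda$-plane, and it does not depend on $t$. It is connected, because the sheets are permuted cyclically over $|\lambda|=R^3$ when $R$ is admissible. The discriminant $\Delta(\lambda)$ of the characteristic polynomial of $M(\lambda)$ is entire and not identically zero.

The eigenline of $M$ extends holomorphically to all points $P\in\Gamma$. Choosing locally a holomorphic vector $c(P)\ne0$ on this line, we obtain Floquet solutions
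\[
Y(x,t,P)=\Phi(x,t,\lambda(P))\,c(P),\qquad\psi=y_1,\qquad W=\Im(\bar y_1y_2).
\]
The zeros of $\psi$ and the sign of $W$ do not depend on the choice of $c$. For each $(x,t)$, Lemma \ref{lpert} shows that $y_1$ does not vanish identically in $P$, and that $r=y_2/y_1$ is a nonconstant meromorphic function on $\Gamma$.

Complex conjugation lifts to an antiholomorphic involution of $\Gamma$. Its fixed set $\Gamma_\R$ is a closed one-dimensional submanifold. Near a point of $\Gamma_\R$ there is a coordinate $\xi$ in which the involution is $\xi\mapsto\bar\xi$, and we can take $c$ real for real $\xi$. The points outside $\Gamma_\R$ at which $\lambda$ and $\mu$ are both real lie over zeros of $\Delta$, so they form a discrete set.

In the first lemma the time is fixed.

\begin{lemm}\label{lsign}
$(i)$ Let $O\subset\Gamma$ be open and connected. If $W\ge0$ on $\R\times O$, then $W>0$ there. The same holds for $-W$.

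$(ii)$ Suppose that, for a dense set of $P\in\Gamma$, the function $W(\cdot,P)$ does not change sign. Then $W$ has no zeros on $\R\times(\Gamma\setminus\Gamma_\R)$. In particular, this conclusion is equivalent to (R).
\end{lemm}

\begin{pf}
$(i)$ By the open mapping theorem, $r(x,\cdot)$ has no poles in $O$, and $\Im r>0$ there. It remains to show that $y_1(x_0,P_0)\ne0$ for $P_0\in O$. Pick $P_1\in O$ with $y_1(x_0,P_1)\ne0$. For $x$ near $x_0$, the values $r(x,P_1)$ lie in a compact subset of the upper half-plane. By the Schwarz--Pick lemma, so do the values $r(x,P_0)$. Thus at $P_0$ we have $y_1'=(b_1+r)y_1$ near $x_0$, with $r$ bounded. If $y_1(x_0,P_0)$ were zero, $y_1$ would vanish on an interval, and then $Y=0$.

$(ii)$ By continuity, $W(\cdot,P)$ does not change sign for any $P$. Suppose that it vanishes identically. Then a nonzero multiple of $\psi$ is real on some interval. By \eqref{ode}, $\lambda$ is real and this multiple is real everywhere, so $\mu$ is real too. Hence $\int_0^{2\pi}W\,dx\ne0$ on $\Gamma\setminus\Gamma_\R$, except possibly on a discrete set. Removing a discrete set does not disconnect a component of $\Gamma\setminus\Gamma_\R$. So $(i)$ applies on each component.
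\end{pf}

Let $\Gamma^0$ be the set of points with $\lambda\notin\R$ and $\Delta(\lambda)\ne0$. If $P\in\Gamma^0$ and $\psi(\cdot,t,P)$ has no zeros, define
\[
\Theta(t,P)=\int|\varphi(x,t,P)|\,dx.
\]
The domain of $\Theta$ is open, and $\Theta$ is a continuous function of $q(t)$ and $P$.

\begin{lemm}\label{lsturm}
$(i)$ For each $t$, $\Theta(t,P)$ is defined for a dense set of $P$.

$(ii)$ If $t_1<t_2$, then $\Theta(t_2,P)\le\Theta(t_1,P)$ whenever both sides are defined.

$(iii)$ If $\Theta(t_0,P)$ is defined and $\varphi(\cdot,t_0,P)$ changes sign, then $\Theta(t,P)<\Theta(t_0,P)$ for $t>t_0$ close to $t_0$.
\end{lemm}

\begin{pf}
$(i)$ The function $y_1\exp(-\int_0^xb_1)$ is holomorphic in $P$, and it is $C^1$ in $(x,P)$ together with all its $P$-derivatives. At a zero of order $j$ in $P$, apply the implicit function theorem to the derivative of order $j-1$. This covers the zero set by countably many $C^1$ curves $P=P(x)$. Their images have measure zero in $\Gamma$.

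$(ii)$ By continuity we may assume that the solution is smooth. After moving $\lambda$ slightly, we may also assume that $\mu^j>0$ for some integer $j\ge1$. For real $\theta$, the function $|\mu|^{-x/2\pi}\Re(e^{-i\theta}\psi)$ is then nontrivial and has period $2\pi j$. By \eqref{heat}, it solves a linear parabolic equation with smooth periodic coefficients. Sturm's theorem (see \cite{A}) says that the number $n(\theta,t)$ of its zeros in a period is nonincreasing in $t$. When $\psi(\cdot,t)$ has no zeros, the area formula for $\arg\psi$ gives $\int_0^\pi n(\theta,t)\,d\theta=j\,\Theta(t,P)$.

$(iii)$ Near $t_0$, the function $\varphi\in C_tH^1$ solves $\varphi_t=(\varphi_x+2\sigma\varphi)_x$ with $\sigma\in L^\infty_tL^4_x$. This linear equation has unique energy solutions, and it preserves the integral and nonnegativity. By the Harnack inequality of Aronson and Serrin \cite{AS}, a nontrivial nonnegative solution is strictly positive at later times. Let $\varphi^\pm$ be the solutions whose data at $t_0$ are the positive and negative parts of $\varphi(t_0)$. For $t>t_0$,
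\[
\Theta(t,P)=\int|\varphi^+-\varphi^-|<\int(\varphi^++\varphi^-)=\Theta(t_0,P).
\]
\end{pf}

\begin{pf}[Proof of Theorem \ref{t1}, first part]
The equivalence of $(i)$ and $(ii)$ follows from Theorem \ref{t2}, time reversal and the local theory. Assume these statements hold. We prove $(iii)$.

Choose times $t_n^\pm\to\pm\infty$ such that $q(t_n^\pm)\to q_\pm$. The data $q_\pm$ have the same curve $\Gamma$ as $q$. We mark the objects attached to their solutions with the subscript $\pm$.

Suppose that $\Theta_\pm(0,P)$ is defined. For small $|t|$ we have $\Theta_\pm(t,P)=\lim_n\Theta(t+t_n^\pm,P)$. This limit does not depend on $t$, because $\Theta(\cdot,P)$ is monotone. By Lemma \ref{lsturm}$(iii)$, $\varphi_\pm(\cdot,0,P)$ does not change sign. Lemmas \ref{lsturm}$(i)$ and \ref{lsign}$(ii)$ now show that $q_+$ and $q_-$ satisfy (R). Hence $\kappa_\pm$ is defined on all of $\Gamma^0$, and
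\[
\lim_n\Theta(t_n^\pm,P)=2\pi|\Im\kappa_\pm(P)|\qquad(P\in\Gamma^0).
\]

The difference $\kappa_+-\kappa_-$ is continuous on $\Gamma^0$ and takes values in $i\Z$. Each component of $\Gamma^0$ covers a half-plane minus a discrete set, so it contains points with $\lambda$ imaginary and arbitrarily large. At such points the multipliers have distinct moduli, and Lemma \ref{lasym}$(ii)$ places $\kappa_+$ and $\kappa_-$ within $\eta$ of the same cube root of $\lambda$. Therefore $\kappa_+=\kappa_-$ on $\Gamma^0$.

The monotone function $\Theta(\cdot,P)$ thus has equal limits at $\pm\infty$, so it is constant on its domain. Lemmas \ref{lsturm} and \ref{lsign}$(ii)$ give (R) for $q(0)$. The same argument for the solution $(a,-p)(-t)$ gives (R) for $(u_0,-v_0)$.
\end{pf}

\section{Sufficiency of condition (R)}

We first relate $(a,-p)$ to the adjoint system. Let $c^*(P)\neq0$ be a left eigenvector of $M$, locally holomorphic on $\Gamma$, and put $Z=(z_1,z_2,z_3)=c^*(P)\Phi^{-1}$. Then $(z_3,-z_2,z_1)^T$ solves a system of the form \eqref{ode} with parameter $-\lambda$.

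The formal adjoint of $L$ is minus the operator attached to $(a,-p)$. Hence $\psi^*=z_3$ is the Floquet solution of $(a,-p)$ at $(-\lambda,1/\mu)$. This is clear for smooth data, and extends to $\X$ by continuity. All that was said about $\psi$, $(y_1,y_2)$ and $W$ at a fixed time applies to $\psi^*$, $(z_3,-z_2)$ and $W^*=\Im(\overline{\psi^*}\psi^*_x)$. Moreover,
\begin{equation}\label{orth}
Z(x,t,P_1)\,Y(x,t,P_0)=c^*(P_1)c(P_0)=0\qquad\text{if }P_0\ne P_1,\ \lambda(P_0)=\lambda(P_1).
\end{equation}
This holds when $\Delta(\lambda)\ne0$, since the multipliers differ, and in general by continuity.

\begin{lemm}\label{linv}
If statement $(iii)$ of Theorem \ref{t1} holds, then $W$ and $W^*$ have no zeros on $\R\times(T_-,T_+)\times(\Gamma\setminus\Gamma_\R)$.
\end{lemm}

\begin{pf}
Fix a compact time interval $J\ni0$ and an $R$ that is admissible for $q(J)$. Let $\Gamma(R)=\{|\lambda|\le R^3\}$. Let $\mathcal T$ be the set of $t\in J$ at which $W$ and $W^*$ are nonzero on $\R\times(\Gamma(R)\setminus\Gamma_\R)$, with the same signs as at $t=0$. By Lemma \ref{lsign}$(ii)$, $0\in\mathcal T$. Near the boundary of $\Gamma(R)$, the required signs hold for all $t\in J$, by Lemma \ref{lasym}$(ii)$. So $\mathcal T$ is closed, by Lemma \ref{lsign}$(i)$. It suffices to show that $\mathcal T$ is open. Fix $t_0\in\mathcal T$.

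The compact one-manifold $\Gamma_\R\cap\Gamma(R)$ has exactly two boundary points, given by $z=\pm R$. They are joined by an arc $\gamma\subset\Gamma_\R$, and $\lambda(\gamma)=[-R^3,R^3]$.

\emph{Step 1: at time $t_0$, $\psi$ and $\psi^*$ have no zeros for $P\in\gamma$.} This is true at the ends of $\gamma$. In particular $\mu>0$ on $\gamma$. Suppose that $P_0$ is the first point of $\gamma$ at which $\psi$ has a zero $x_0$. Take a small half-disc at $P_0$ with diameter on $\gamma$.

In the open half-disc, the increment of $\arg\psi$ over a period is continuous in $P$, and is congruent modulo $2\pi$ to the principal value of $\arg\mu$. The two are equal near the points of $\gamma$ that precede $P_0$, so they are equal throughout. Choose $x_1$ with $|x_1-x_0|<2\pi$ and $\psi(x_1,P_0)\ne0$. Since $\arg\psi$ is monotone in $x$,
\[
\Big|\arg\frac{\psi(x_0,P)}{\psi(x_1,P)}\Big|\le|\arg\mu(P)|\to0\qquad\text{as $P\to P_0$ in the half-disc.}
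\]
This is impossible for a holomorphic function with an isolated zero at $P_0$. The proof for $\psi^*$ is the same.

\emph{Step 2: at time $t_0$, $(y_1,y_2)\ne0$ and $(z_2,z_3)\ne0$ on $\R\times(\Gamma_\R\cap\Gamma(R))$.} Suppose that $y_1=y_2=0$ at $(x_0,P_0)$, so that $y_3\ne0$ there. By Step 1, $P_0\notin\gamma$. Take $P_1\in\gamma$ with $\lambda(P_1)=\lambda(P_0)$. Then \eqref{orth} gives $\psi^*(x_0,P_1)=0$, contrary to Step 1. The other claim is symmetric.

\emph{Step 3.} Near a point of $\Gamma_\R\cap\Gamma(R)$, the quotient $W/\Im\xi$ extends continuously in $(x,t,\xi)$ to $\Im\xi=0$. Its value there is $y_1\partial_\xi y_2-y_2\partial_\xi y_1$. At time $t_0$ one of $y_1,y_2$ is nonzero, by Step 2. The corresponding quotient $y_2/y_1$ or $y_1/y_2$ is holomorphic in $\xi$ and is real only for real $\xi$, so its derivative does not vanish. Thus $W/\Im\xi\ne0$ at time $t_0$, and likewise for $W^*$. By the compactness of $[0,2\pi]\times\Gamma(R)$, all times near $t_0$ belong to $\mathcal T$.
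\end{pf}

If $f$ maps the upper half-plane $\C^+$ holomorphically into itself, then $\Im f(ik)\le k\Im f(i)$ for $k\geq1$. Small holes change this only slightly.

\begin{lemm}\label{lholes}
Let $\Omega$ be obtained from $\{z\in\C^+:|z|>R_0\}$ by removing disjoint closed discs centered at the points of $\Sigma$, whose radii tend to zero at infinity. Let $z_1\in\Omega$ and $\epsilon>0$. There is $C$ such that every holomorphic $f:\Omega\to\C^+$ satisfies
\[
\Im f(ik)\le Ck^{1+\epsilon}\,\Im f(z_1)\qquad(k\ge C).
\]
\end{lemm}

\begin{pf}
By Harnack's inequality and iteration, it suffices to prove that $\Im f(2ik)\le2^{1+\epsilon}\Im f(ik)$ for large $k$, uniformly in $f$. Suppose that this fails for $f_j$ and $k_j\to\infty$. Put
\[
g_j(z)=\frac{f_j(k_jz)-\Re f_j(ik_j)}{\Im f_j(ik_j)},\qquad h_j=\frac{g_j-i}{g_j+i}.
\]
Then $|h_j|<1$ and $h_j(i)=0$. A subsequence converges to a function $h$, locally uniformly on $\C^+$ minus the rays $\arg z=\pi/3$ and $\arg z=2\pi/3$.

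Let $O$ be a disc with closure in $\C^+$. It meets $O(k_j)$ rescaled holes, each of radius $o(1/k_j)$, so their total circumference tends to zero. By Cauchy's formula, for $z\in O$ off the two rays,
\[
h_j(z)=\frac1{2\pi i}\int_{\partial O\setminus\text{holes}}\frac{h_j(w)}{w-z}\,dw+o(1).
\]
These integrals form a normal family on $O$. Hence $h$ extends holomorphically to $\C^+$, with $|h|\le1$ and $h(i)=0$. The Schwarz lemma gives $|h(2i)|\le1/3$. Therefore $\lim\Im g_j(2i)\le2$, a contradiction.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t1}, second part]
Assume $(iii)$. Apply Lemma \ref{lasym}$(ii)$ to $q(0)$ with $\eta\to0$. The maps $z\mapsto(z^3,e^{2\pi\kappa(z)})$ for different $\eta$ agree for large $z=ik$, where they all select the middle multiplier. So they agree on their common domains. They lift to a holomorphic map $z\mapsto P(z)\in\Gamma$ on a domain $\Omega$ as in Lemma \ref{lholes}, and $W(\cdot,0,P(z))>0$ on $\Omega$. By Lemma \ref{linv},
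\[
f_{x,t}(z)=r(x,t,P(z))
\]
maps $\Omega$ holomorphically into $\C^+$, for every $x$ and every $t\in(T_-,T_+)$.

Fix $z_1\in\Omega$ with $\Im z_1=1/4$ and $\Re z_1$ large. The Floquet solution at $P(z_1)$ is rotating at all times, with $\varphi(x,t)=\Im f_{x,t}(z_1)$. Its mean $[\varphi]$ is a continuous determination of $(2\pi)^{-1}\arg\mu$, so it is constant in $t$. It is less than $1/2$ by Lemma \ref{lasym}$(ii)$.

Let $k=K(q(t))+C$ with $C$ large. By Lemma \ref{lasym}$(i)$, $\Im f_{x,t}(ik)\ge k/2$ for all $x$. Lemma \ref{lholes} with $\epsilon=1/8$ then gives $\|1/\varphi(t)\|_\infty\lesssim k^{1/8}$. By Lemma \ref{langle},
\[
K(q(t))\lesssim(K(q(t))+C)^{1/2},
\]
with constants independent of $t$. So $K(q(t))$ is bounded on $(T_-,T_+)$, and Lemma \ref{lcomp} gives $(ii)$.
\end{pf}

\section{The set $\W$}

\begin{lemm}\label{lgen}
Let $q$ be smooth and let $R$ be admissible. There are real data arbitrarily close to $q$ for which all zeros of $\Delta$ in $|\lambda|\le R^3$ are simple.
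\end{lemm}

\begin{pf}
Write $L\psi=\lambda\psi$ as a system for $(\psi,\psi',\psi'')$, with matrix $\mathcal A$ and fundamental matrix $\Phi$, where $\Phi(0)=I$. Complex variations of $q$ change $\mathcal A_{31}$ and $\mathcal A_{32}$ arbitrarily. They change the monodromy by $M^{-1}\dot M=\int_0^{2\pi}\Phi^{-1}\dot{\mathcal A}\Phi\,dx$.

These matrices span all traceless matrices. Indeed, let a traceless $B$ be orthogonal to them for the trace form, and put $\Psi=\Phi B\Phi^{-1}$. Then $\Psi_{13}=\Psi_{23}=0$. The equation $\Psi'=\mathcal A\Psi-\Psi\mathcal A$ gives in turn $\Psi_{12}=0$, then $\Psi_{11}=\Psi_{22}=\Psi_{33}=0$, then $\Psi_{21}=\Psi_{32}=0$, and finally $\Psi_{31}=0$. So $B=0$.

By compactness, there are real smooth $q_1,\dots,q_N$ such that the monodromy $M(\lambda,\theta)$ of $q+\sum\theta_jq_j$ is a submersion into $SL_3(\C)$, for $\lambda$ near the closed disc and small $\theta\in\C^N$. On $SL_3(\C)$, the discriminant and its differential vanish together only at matrices with a triple eigenvalue or an eigenspace of dimension at least two. These form a set of complex codimension two, so its preimage projects to a null set of $\theta$. Apply Sard's theorem to the projection onto $\theta$ of the remaining, smooth part of $\{\Delta(\lambda,\theta)=0\}$. It shows that the zeros of $\Delta(\cdot,\theta)$ in the disc are simple for almost every small $\theta$.

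There are no zeros on $|\lambda|=R^3$. So the product of the squared differences of the zeros in the disc is holomorphic in $\theta$. It is not identically zero, and hence it is nonzero for some arbitrarily small real $\theta$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t3}]
Let $q(0)\in\W$, and let $\lambda$ and $\psi$ be as in the definition. After conjugating $\psi$ we may assume $\varphi>0$. The multiplier is not real while $\lambda$ is real, so it is simple. Hence $\W$ is open.

As long as $\psi(t)$ is rotating, $[\varphi]<1/2$ is constant. Lemma \ref{langle} then bounds $\|\sigma\|_2$, $\|\nu\|_2$ and $K(q(t))$ uniformly. The first two bounds show that $\varphi$ and $\min|\psi|/\max|\psi|$, taken over a period, stay away from zero. So $\psi(t)$ is rotating on all of $(T_-,T_+)$. Thus $\W$ is invariant, and $\W\subset\G$ by Lemma \ref{lcomp}.

The set $\G\setminus\W$ is closed. Suppose that it contains a nonempty open set. Pick a smooth datum in this set and a large admissible $R$, and perturb the datum as in Lemma \ref{lgen}. We obtain $q\in\G\setminus\W$ such that $\Delta$ has only simple zeros in $|\lambda|\le R^3$, and $|\kappa-z|\le2\eta$ on $|z|=R$.

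By Theorem \ref{t1} and Lemma \ref{lsign}, $\kappa$ is holomorphic on $\Gamma\setminus\Gamma_\R$. Let $\kappa_1,\kappa_2,\kappa_3$ be its values over a point $\lambda$ of the upper half-disc. They extend continuously to the real axis as an unordered triple. Their sum lies in $i\Z$ because $\det M=1$, and it is small on the semicircle, so it is zero. Consider the holomorphic function
\[
D(\lambda)=\prod_{j<l}g(\kappa_j-\kappa_l),\qquad g(w)=w^2+1.
\]
It has no zeros in the open half-disc. At such a zero, two distinct points of $\Gamma$ would have the same $(\lambda,\mu)$, and this forces a multiple zero of $\Delta$. On the semicircle, $D/(-27\lambda^2)$ is close to $1$.

The zeros of $\Delta$ divide $[-R^3,R^3]$ into \emph{bands}, where two multipliers are not real, and \emph{gaps}, where the three multipliers are real and distinct. Bands and gaps alternate, and $\pm R^3$ lie in bands. On a band the triple is $\kappa_0,\kappa_+,\kappa_-$, with $\kappa_-=\bar\kappa_+$ and $\kappa_0$ real. The number $\rho=\Im\kappa_+>0$ is not in $\frac12\Z$. Since $q\notin\W$, we have $\rho>1/2$. Hence
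\[
D=(1-4\rho^2)\,|g(\kappa_+-\kappa_0)|^2<0\qquad\text{on the bands.}
\]
On a gap the imaginary parts are constant, equal to $0$ and $\pm n/2$ for an integer $n\ge1$. We keep the names $\kappa_0,\kappa_\pm$. At both ends of the gap $\kappa_-=\bar\kappa_+$. The multiplier $e^{2\pi\kappa_0}$ differs from the other two on the closed gap, because the zeros of $\Delta$ are simple.

Suppose that $n=1$, and let $f=\kappa_+-\kappa_--i$. Then $f^2$ is holomorphic near the closed gap, positive inside it, and has simple zeros at its ends. Continuing $f$ through the upper half-plane, we see that $f/i=2\rho-1$ has opposite signs on the two adjacent bands. This contradicts $\rho>1/2$. So $n\ge2$ on every gap, and there
\[
D=g(\kappa_+-\kappa_-)\,g(\kappa_+-\kappa_0)\,\overline{g(\bar\kappa_--\kappa_0)}.
\]
The three points at which $g$ is evaluated lie in $\{\Im w\ge1\}\setminus\{i\}$. On this set $g$ has no zeros and has a continuous argument. At both ends of the gap, the first point is $in$ and the other two coincide. Hence $\arg D$ has no net increment across the gap.

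So $\arg D$ increases by $0$ along the diameter and by $2\pi$ along the semicircle. By the argument principle $D$ has a zero in the half-disc, a contradiction.
\end{pf}

\begin{pf}[Proof of Corollary \ref{c1}]
By Lemma \ref{langle}, every datum in $\W$ has $[a]<1/4$, that is, $[u_0]<1$. So $(ii)$ follows from Theorems \ref{t2} and \ref{t3}.

We turn to $(i)$. Condition \eqref{hill} holds when $u_0\le1$, because the frequencies of $f$ lie in $\frac14+\Z$. It is preserved by mollifying $u_0$ and by subtracting positive constants. For smooth $u_0$, let $\mathcal E(\theta)$ be the lowest eigenvalue of Hill's operator $-\partial_x^2-a/4$ under the condition $f(x+2\pi)=e^{i\theta}f(x)$. Since $\G$ is closed, we may assume that $u_0$ is smooth, that $\mathcal E(\pi/2)>0$, and that $\mathcal E(0)\ne0$. As $p=0$ initially, products of solutions of $f''+\frac a4f=0$ solve $L\psi=0$.

If $\mathcal E(0)<0$, then $\mathcal E(\theta)=0$ for some $\theta\in(0,\pi/2)$. The corresponding eigenfunction $f$ belongs to the first band. It has constant $\Im(\bar ff')\ne0$, and its argument changes by $\theta$ over a period. So $f^2$ is rotating with angle $2\theta<\pi$, and the datum lies in $\W$.

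If $\mathcal E(0)>0$, Hill's equation has positive Floquet solutions $f_1,f_2$ with reciprocal multipliers different from $1$. Then $\psi_1=f_1^2$ and $\psi_2=f_1f_2$ have simple real multipliers. Neither $\psi_1$ nor $w=\psi_1\psi_2'-\psi_1'\psi_2$ has a zero. As long as this remains true under the flow, there is a substitution $G$ that brings the two vectors $Y$ to the forms $(*,0,0)^T$ and $(*,*,0)^T$. In the resulting representation,
\[
e_0=e_1=e_2=0,\qquad b_1=\psi_1'/\psi_1,\qquad b_1+b_2=w'/w.
\]
Now \eqref{miura} gives $\int(b_1^2+b_1b_2+b_2^2)=-\int a$, which is the usual $L^2$ conservation law for the Miura variables. So $\psi_1$ and $w$ cannot acquire zeros, and $K(q(t))$ is bounded. The solution is global by Lemma \ref{lcomp}.
\end{pf}

\end{document}
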